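\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\title{Nonpolygonality and H\"older regularity of limit shapes\\ in i.i.d.\ first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider i.i.d.\ first-passage percolation on $\Z^d$, $d\ge2$, with any nonconstant edge weights that have finite mean and subcritical mass at zero. We prove that, for some $\alpha>0$, every cap of depth $t$ of the limit shape has diameter at least $ct^{1-\alpha}$. Hence the limit shape is never a polytope, its extreme points have positive Hausdorff dimension, and in the plane its boundary is a $C^{1,\alpha}$ curve. In every dimension, infinitely many species can coexist in the associated growth model.
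\end{abstract}

\section{Introduction}

Fix $d\ge2$. Let $\mathcal M$ be the set of probability measures $\mu$ on $[0,\infty)$ that have finite mean and satisfy $\mu(\{0\})<p_c$, where $p_c$ is the bond percolation threshold of $\Z^d$. Give the nearest-neighbor edges of $\Z^d$ independent weights $\tau_e$ with law $\mu\in\mathcal M$. The \emph{passage time} $\tau(\gamma)$ of a path is the sum of its weights, and $\tau(x,y)$ is the least passage time of a path from $x$ to $y$. Almost surely it is attained, by a path called a \emph{geodesic}. We write $|\cdot|$ for the Euclidean norm.

\begin{theorem}[Cox and Durrett \cite{CD}, Kesten \cite{Ke}]\label{shape}
For $\mu\in\mathcal M$ there is a norm $g$ on $\R^d$ such that $(\tau(0,x)-g(x))/|x|\to0$ almost surely and in $L^1$ as $|x|\to\infty$. Moreover $\E\tau(0,x)\ge g(x)$ for all $x\in\Z^d$.
\end{theorem}

The unit ball $B_\mu$ of $g$ is the \emph{limit shape}. It is an $\ell^1$-ball when $\mu$ is a point mass, and it has long been expected not to be a polytope otherwise. The first nonpolygonal examples were built by Damron and Hochman \cite{DH}, for $d=2$, from the flat edges found by Durrett and Liggett \cite{DL} and Marchand \cite{Ma}. These laws have a large atom at the bottom of the support, and Auffinger and Damron \cite{AD} then treated all planar laws of that kind. Dembin, Elboim and Peled \cite{DEP} obtained arbitrarily many extreme points for suitable small perturbations of a constant.

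Recently, a manuscript of OpenAI \cite{OAI} proved that the planar limit shape has a $C^1$ boundary for Gamma weights and is strictly convex for exponential weights. (A later improvement of \cite{OAI} is mentioned in \cite[Section 1.4]{JRS2}; we have not been able to consult it.) Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the differentiability proof to planar last-passage percolation with general weights whose positive part has more than four moments, and they expect the same extensions for first passage. The regularity theorems of \cite{OAI,JRS} are two-dimensional and give no modulus of continuity.

Our main result is quantitative, and it holds in every dimension and for every nondegenerate law. A \emph{cap of depth $t$} is a set $\{x\in B_\mu:\ell(x)\ge1-t\}$, where $\ell$ is a linear functional with $\max_{B_\mu}\ell=1$. The caps at a vertex of a polytope have diameter of order $t$.

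\begin{theorem}\label{main}
Let $d\ge2$ and suppose that $\mu\in\mathcal M$ is not a point mass. There are $\alpha\in(0,1)$ and $c>0$ such that every cap of $B_\mu$ of depth $t\in(0,1]$ has diameter at least $ct^{1-\alpha}$.
\end{theorem}

Write $\ext(B_\mu)$ for the set of extreme points. A boundary point is \emph{conical} if its cone of outer normals has nonempty interior.

\begin{theorem}\label{geometry}
Let $\mu$ and $\alpha$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(1)] $B_\mu$ has no conical point. In particular it is not a polytope.
\item[(2)] The Hausdorff dimension of $\ext(B_\mu)$ is at least $\alpha$.
\item[(3)] If $d=2$, then $\partial B_\mu$ is a curve of class $C^{1,\alpha}$.
\end{enumerate}
\end{theorem}

As far as we know, (2) and (3) are new even for exponential weights in the plane. Part (3) cannot be extended to $d\ge3$ in this generality. Indeed, suppose that $\mu$ lives on $[1,\infty)$ and that $\mu(\{1\})$ exceeds the threshold of planar oriented percolation. Then $g\ge\|\cdot\|_1$, with equality at $e_1+e_2$ by \cite{DL,Ma}. So all the functionals $x_1+x_2+\sum_{i\ge3}\lambda_ix_i$ with $|\lambda_i|\le1$ support $B_\mu$ at one point. The normal cone there has dimension $d-1$, the most that (1) allows. Nor can strict convexity hold for all these laws, and we do not address it.

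We next consider the Richardson-type competition model. Species $i$ starts at a site $x_i$, crosses each edge $e$ in time $\tau_e$, and keeps the sites that it reaches strictly before all other species. Its territory is therefore
\[
V_i=\{y\in\Z^d:\tau(x_i,y)<\tau(x_j,y)\text{ for all }j\ne i\}.
\]
The species \emph{coexist} if all the territories are infinite. Hoffman \cite{Ho} related coexistence to the number of sides of the limit shape (see also \cite{Ah}), and infinite coexistence was deduced in \cite{DH,AD} for the planar laws considered there.

\begin{theorem}\label{coex}
Let $d\ge2$, suppose that $\mu\in\mathcal M$ is not a point mass, and let $\eta>0$. There are sites $x_1,x_2,\ldots$ from which infinitely many species coexist with probability at least $1-\eta$.
\end{theorem}

There is also a consequence for the \emph{graph of infection}, the union of all geodesics from the origin. By \cite[Theorem 1.5]{DH}, if $d=2$, $\mu$ is not purely atomic and $B_\mu$ has at least $s$ extreme points, then this graph almost surely has at least $4\fl{(s-4)/12}$ ends. By Theorem~\ref{geometry} it has infinitely many ends for every such $\mu\in\mathcal M$.

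Our proof shares its basic mechanism with the differentiability proof of \cite{OAI}. A local saving is amplified by independent parallel trials and oriented percolation, and a count of disjoint witnesses along a long geodesic shows that savings exist. Counts of this type go back to Kesten \cite{Ke}; compare also Alexander \cite{Al}. We add two things. First, savings are measured against the cost of travel already achieved at a finite scale, rather than against a tangent of $g$. This allows an induction on scales in which a convex body loses a fixed fraction of its volume at each successful step, and it gives the power law in all dimensions. Second, we bound the efficiency of thin tubes by an argument that needs no regularity of $\mu$ and also applies inside percolation cones.

\section{Background on the limit shape}

From now on $\mu\in\mathcal M$ is not a point mass. Constants $c,C,C_0,\ldots$ are positive and depend only on $\mu$ and $d$ unless we say otherwise. We use Harris' inequality and the following three standard results.

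\begin{theorem}[{Kesten \cite[Proposition 5.8]{Ke}}]\label{kesten}
For i.i.d.\ nonnegative weights with mass less than $p_c$ at zero, there are $c_0,c,C>0$, depending on their law, with the following property. The probability that some self-avoiding path from $0$ has at least $n$ edges and passage time less than $c_0n$ is at most $Ce^{-cn}$.
\end{theorem}

\begin{theorem}[van den Berg and Kesten \cite{BK,Ke}]\label{bk}
Let each of the events $E_1,\ldots,E_k$ say that some path $\gamma$ in a given finite family of self-avoiding paths has passage time at most a given number $t(\gamma)$. The probability that they are all realized by pairwise edge-disjoint paths is at most $\prod_i\P(E_i)$.
\end{theorem}

\begin{theorem}[{\cite[Section 10]{Du} combined with \cite{LSS}}]\label{op}
Consider oriented percolation with bonds $(i,m)\to(i\pm1,m+1)$, $i+m$ even, and a given finite range of dependence. There are $\eta,c,C>0$, depending only on the range, such that the following holds if every bond is open with probability at least $1-\eta$. With probability at least $1-Ce^{-ck}$, one of $k$ given consecutive sites on level $0$ begins an infinite open path.
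\end{theorem}

Let $g_b$ be the norm associated with the truncated weights $\tau_e\wedge b$. Then $g_b\uparrow g$ as $b\to\infty$, by continuity of the time constant (\cite{CK}, \cite[Theorem 6.9 and Remark 6.18]{Ke}). We need a rate. The bypass argument below is standard; see \cite{DHJLS} for closely related estimates.

\begin{lem}\label{trunc}
For large integers $b$ and all $x$, we have $0\le g(x)-g_b(x)\le Ce^{-cb}|x|$.
\end{lem}

\begin{proof}
Call a vertex heavy if it meets an edge of weight greater than $b_1$. Let $\mathcal C_y$ be the cluster of heavy vertices at $y$ for $\ell^\infty$-adjacency. By a Peierls argument we can fix $b_1$ so that $\P(|\mathcal C_y|\ge j)\le e^{-j}$. Call $y$ bad if $3^db_1|\mathcal C_y|\ge b$. This event has probability at most $e^{-cb}$ and depends only on edges within distance $Cb$ of $y$.

Fix $x\in\Z^d\setminus\{0\}$ and a self-avoiding geodesic from $0$ to $nx$ for the weights $\tau_e\wedge b$. By Theorem~\ref{kesten}, with probability tending to one it has at most $L=Cn|x|$ edges. Suppose it uses an edge $e$ with $\tau_e>b$, and that an endpoint $y$ of $e$ is farther than $Cb$ from $0$ and $nx$. Then $y$ is bad. Otherwise the geodesic meets the exterior $\ell^\infty$-boundary of $\mathcal C_y$ both before and after $e$. This boundary is connected in $\Z^d$ \cite[Lemma 2.23]{Ke}, has at most $3^d|\mathcal C_y|$ vertices, and contains no heavy vertex. It therefore gives a bypass of passage time less than $b$, which is impossible.

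A path with $\rho L$ bad vertices contains $k=\lceil\rho L/(Cb)^d\rceil$ of them that are far enough apart to be independent. There are at most $(CL/k)^{dk}$ sequences of $k$ vertices that lie in order on some path of length at most $L$ from $0$. So the probability that such a path exists is at most $((Cb^d/\rho)^de^{-cb})^k$. This tends to zero with $n$ if $\rho=e^{-c'b}$, with $c'$ small and $b$ large. Hence $g_{b+1}(x)-g_b(x)\le Ce^{-c'b}|x|$. Sum over $b$, and extend to real $x$ by homogeneity and continuity.
\end{proof}

Let $r_\mu$ be the minimum of the support of $\mu$, and fix $b_0>r_\mu$.

\begin{lem}\label{kappa}
There is $\kappa\ge0$ such that $\mu([0,\kappa])>0$, $g_{b_0}\ge\kappa\|\cdot\|_1$ and $g_{b_0}(e_1)>\kappa$.
\end{lem}

\begin{proof}
If $\mu(\{r_\mu\})<p_c$, then Theorem~\ref{kesten} for the weights $\tau_e\wedge b_0-r_\mu$ gives $g_{b_0}\ge(r_\mu+c)\|\cdot\|_1$. Take $\kappa=r_\mu+c/2$.

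Otherwise $r_\mu>0$, and we take $\kappa=r_\mu$. A self-avoiding path from $0$ to $ne_1$ with truncated passage time at most $(1+\eta)r_\mu n$ has at most $(1+\eta)n$ steps, and at least $n$ of them equal $e_1$. The exponential growth rate of the number of such step sequences tends to zero with $\eta$. Since $\tau_e\wedge b_0$ is not constant, each path is this fast with probability at most $e^{-cn}$, uniformly in small $\eta$. Thus $g_{b_0}(e_1)>r_\mu$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

Let $\eps>0$ be small and put $b=\lceil\log^2\eps\rceil$. \emph{In Sections~\ref{secmain}--\ref{sectube} the weights are truncated at $b$, and $\tau$ and $g$ refer to the truncated weights.} The bounds $c|x|\le g(x)\le C|x|$, Theorem~\ref{kesten} and Lemma~\ref{kappa} hold uniformly in $b\ge b_0$.

Fix a linear functional $\ell\le g$ that is injective on $\Z^d$, and a vector $v$ with $\ell(v)=g(v)=1$. Constants will not depend on $\eps$, $\ell$ or $v$. Put $H=\ker\ell$ and $\pi x=x-\ell(x)v$. We shall find a constant $\beta\in(0,1]$ such that, for small $\eps$,
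\begin{equation}\label{goal}
g(v+\eps u)\le1+\eps^{1+\beta}\qquad\text{for some }u\in H\text{ with }|u|=1.
\end{equation}

For a path $\gamma$ from $x$ to $y$, write $\Delta\gamma=y-x$, and define its \emph{excess} by $h(\gamma)=\tau(\gamma)-\ell(\Delta\gamma)$. It is a \emph{bridge} if it is self-avoiding and $\ell(x)\le\ell(z)\le\ell(y)$ for all its vertices $z$. A concatenation of bridges is a bridge, and excess is additive.

Upper bounds on the excess will be recorded by a \emph{gauge}. By this we mean a lower semicontinuous, convex, positively homogeneous function $F$ on $\{\ell\ge0\}$ with $0<F(y)\le C_0|y|$ for $y\ne0$. The constant $C_0$ is chosen in Lemma~\ref{start}. To a gauge we attach
\begin{gather*}
\delta=F(v),\qquad \bar v=v/\delta,\qquad N(x)=\min\{F(y):\ell(y)\ge0,\ \pi y=\pi x\},\\
\|x\|=N(x)+N(-x),\qquad |x|_F=\max\{\|x\|,\delta|\ell(x)|\},\qquad \cP=\{\phi\text{ linear}:\phi\le N\}.
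\end{gather*}
Thus $\delta$ is the price of moving forward, and $N$ is the price of moving sideways when forward distance is unrestricted. The function $N$ is sublinear and depends only on $\pi x$, and $|\cdot|_F\le C|\cdot|$ is a norm on $\R^d$. Elements of $\cP$ vanish at $v$, so we regard $\cP$ as a convex body in $H^*$. Its support function is $N$, and its width in a unit direction $u$ is $\|u\|$. Objects attached to a second gauge $F'$ carry a prime.

Adding to $y$ a minimizer for $N(-y)$ gives a multiple of $v$, so
\begin{equation}\label{time}
\delta\ell(y)\le F(y)+N(-y)\qquad\text{if }\ell(y)\ge0.
\end{equation}
In particular, a minimizer $y$ for $N(x)$ has $\delta\ell(y)\le\|x\|$. If $|x|_F\le R$, it follows that $x+2R\bar v=y+t\bar v$ with $0\le t\le3R$. Hence
\begin{equation}\label{pad}
F(x+2R\bar v)\le4R\qquad\text{if }|x|_F\le R.
\end{equation}

For $x,y\in\R^d$, let $A_F(x,y;t)$ be the event that there is a bridge from $\fl x$ to $\fl y$ with excess at most $t$, all of whose vertices $z$ satisfy
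\[
N(z-x)+N(y-z)\le2t.
\]
Such vertices satisfy $|z-x|_F\le2t+|y-x|_F+C$. We have $A_F\subseteq A_{F'}$ when $F'\le F$, and sublinearity of $N$ gives
\begin{equation}\label{concat}
A_F(x,y;t)\cap A_F(y,y';t')\subseteq A_F(x,y';t+t').
\end{equation}
We say that $F$ is \emph{attained at scale} $s\ge b$ if
\begin{equation}\label{attain}
\P\bigl(A_F(x,\,x+y+t\bar v;\,F(y)+2t)\bigr)\ge1-e^{-t/s}
\end{equation}
for all $x,y\in\R^d$ with $\ell(y)\ge0$ and all $t\ge s$. In that case $F$ is attained at all larger scales. Also $g-\ell\le F$, as one sees by letting $y\to\infty$ along a ray and using Theorem~\ref{shape}.

\begin{lem}\label{start}
For a suitable $C_0$ and small $\eps$, the gauge $F_0=C_0|\cdot|$ is attained at scale $b$.
\end{lem}

\begin{proof}
Put $y'=y+t\bar v$. Since $\ell(y')\ge cb$ is large, there is a deterministic bridge $\gamma$ from $\fl x$ to $\fl{x+y'}$ that has at most $C_1|y'|$ edges and stays within distance $C_1$ of the segment $[x,x+y']$. To build it, begin and end with a fixed large number of steps in the coordinate direction that maximizes $\ell$, and follow a straight line in between. Let $m$ be the mean of $\mu$ and $C_0=2C_1m$. Since $\E e^{\tau_e/b}\le e^{2m/b}$, we have $\P(\tau(\gamma)>F_0(y')+t)\le e^{-t/b}$. Finally, $h(\gamma)\le\tau(\gamma)$, $F_0(y')\le F_0(y)+t$, and $N(z-x)+N(x+y'-z)\le F_0(y')+C$ on $\gamma$.
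\end{proof}

The theorem rests on two propositions, proved in Sections~\ref{secstep} and~\ref{sectube}. The first says that passing to a larger scale makes either sideways travel somewhat cheaper or forward travel much cheaper.

\begin{prop}\label{step}
Let $M$ be a sufficiently large integer, and let $\eps$ be sufficiently small depending on $M$. Suppose that $F$ is attained at scale $s$ and that $\delta\ge\eps$. Then there is a gauge $F'\le F$, with $\delta'\ge M^{-5}\delta$, for which one of the following holds:
\begin{enumerate}
\item[(i)] $F'$ is attained at scale $M^4s$, and $\vol\cP'\le(1-M^{-4d})\vol\cP$;
\item[(ii)] $F'$ is attained at scale $s\log^2M$, and $\delta'\le M^{-1/2}\delta$.
\end{enumerate}
\end{prop}

The second says that very efficient travel in a thin tube forces a nearly flat direction.

\begin{prop}\label{tube}
Put $\Lambda=18d+46$. Let $\eps$ be small, let $w\ge b$ be an integer, and let $w^\Lambda\le n\le e^w$. Suppose that the passage time from $0$ to $\fl{nv}$, over paths within Euclidean distance $w$ of $[0,nv]$, has mean at most $n+w$. Then there are a unit vector $u\in H$ and $\vartheta\ge cw^2/n$ such that $g(v+\vartheta u)\le1+C\vartheta/w$.
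\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $M$ large enough for Proposition~\ref{step} and such that $M^{1/4}>2(\log M)^{7\Lambda}$. In this proof constants may depend on $M$. Starting from $F_0$, apply the proposition
\[
K=\Bigl\lfloor\frac{\log(1/\eps)}{6\log M}\Bigr\rfloor
\]
times. This is allowed, since at every stage $\delta\ge cM^{-5K}\ge\eps$. Let $F$ be the last gauge and $s$ its scale, and let $D=\min\{\|u\|:u\in H,\ |u|=1\}$ be the minimal width of $\cP$.

We claim that there are a unit vector $u\in H$ and $\vartheta\ge\eps$ with
\begin{equation}\label{slope}
g(v+\vartheta u)\le1+C\eps^c\vartheta.
\end{equation}
By convexity, \eqref{slope} then holds with $\vartheta=\eps$, which gives \eqref{goal}.

The claim holds if $D\le C\eps^c$. Indeed, take a unit $u\in H$ with $\|u\|=D$, and put $\vartheta=\delta/(2D)\ge\eps$. By \eqref{pad}, $g(v+\vartheta u)-1\le F(v+\vartheta u)\le4D\vartheta$. A convex body in $H^*$ of minimal width $D$ has volume at least $cD^{d-1}$, and the initial body has volume at most $C$. So this settles the case in which (i) occurred at least $K/(4\log M)$ times. It also settles the case $D\le2^{-K}$.

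In the remaining case, since $b\le CK^2$,
\[
D>2^{-K},\qquad s\le be^K(\log M)^{2K}\le(\log M)^{3K},\qquad\delta\le CM^{-K/4}.
\]
Put $w=\lceil(\log M)^{7K}\rceil$ and $n=s^2/\delta$, so that $w^\Lambda\le n\le e^w$. Apply \eqref{attain} with $x=y=0$ and $t=s^2$. With probability at least $1-e^{-s}$ there is a bridge from $0$ to $\fl{nv}$ with excess at most $2s^2$ whose vertices satisfy $|\pi z|\le4s^2/D\le w/2$. The complementary event contributes at most $Cbne^{-s}\le1$ to the mean passage time in the tube. So Proposition~\ref{tube} applies. It gives \eqref{slope}, because $cw^2/n\ge\delta\ge\eps$ and $w\ge\eps^{-c}$.

It remains to return to the untruncated weights. Let $\max_{B_\mu}\ell_0=1$, and let $B$ be the unit ball of the truncated norm. By Lemma~\ref{trunc}, $B_\mu\subseteq B\subseteq(1+\eps^2)B_\mu$. Choose $\ell$ injective on $\Z^d$ with $\max_B\ell=1$ and $|\ell-\ell_0|\le C\eps^2$, and let $v$ attain the maximum. Take $u$ as in \eqref{goal}, and divide $v$ and $v+\eps u$ by $(1+\eps^2)(1+\eps^{1+\beta})$. We obtain two points of $B_\mu$, at distance at least $\eps/2$ from each other, at which $\ell_0\ge1-C\eps^{1+\beta}$. As $\eps$ is any small number, the theorem follows with $\alpha=\beta/(1+\beta)$.
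\end{proof}

\section{Proof of Proposition~\ref{step}}\label{secstep}

Let $F$ be attained at scale $s$. In this section distances are measured in $|\cdot|_F$, and constants do not depend on $F$, $s$ or $M$. Since $s\ge b$ is large, edges and rounding errors $x-\fl x$ have length at most $s$. A bridge \emph{$R$-follows} $[x,y]$ if it starts within $R$ of $x$, ends within $R$ of $y$, and stays within $R$ of the segment $[x,y]$.

We first show how to make the endpoints of a bridge deterministic.

\begin{lem}\label{pin}
Let $R\ge s$, and let $\mathcal B$ be a finite family of bridges that start within $R$ of $x$ and end within $R$ of $y$. Suppose that with probability $p$ some member has excess at most $t$. Then with probability at least $p(1-e^{-R/s})^2$ there is a bridge from $\fl{x-3R\bar v}$ to $\fl{y+3R\bar v}$ with excess at most $t+12R$, which consists of a member of $\mathcal B$ and two pieces lying within $20R$ of $x$ and of $y$ respectively.
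\end{lem}

\begin{proof}
Let $E_{x'}$ be the event that $x'$ maximizes $\ell$ among the starting points of members with excess at most $t$. It depends only on edges in $\{\ell\ge\ell(x')\}$. The event $A_F(x-3R\bar v,x';6R)$ depends only on edges in $\{\ell\le\ell(x')\}$, and it has probability at least $1-e^{-R/s}$ by \eqref{pad} and \eqref{attain}. The two sets of edges are disjoint because $\ell$ is injective on $\Z^d$. Summing over $x'$ attaches the first piece. For the second piece, repeat the argument with the family of extended bridges, using the final point that minimizes $\ell$.
\end{proof}

The next lemma turns a way of traveling that succeeds with fixed probability into a new gauge.

\begin{lem}\label{update}
For every $p>0$ there is $C_p$ with the following property. Let $R\ge s$, $q\in\R$, and $z\in\R^d$ with $\ell(z)\ge0$. Suppose that for every $x\in\R^d$ and $\lambda\in[0,1]$, with probability at least $p$, some bridge with excess at most $\lambda q+R$ $R$-follows $[x,x+\lambda z]$. Then there is a gauge $F'\le F$, attained at scale $C_pR$, such that
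\[
F'(z+t\bar v)\le q+C_pR\quad\text{for some }t\ge0,\qquad\text{and}\qquad\delta\le C_p(1+|z|_F/R)\,\delta'.
\]
\end{lem}

\begin{proof}
Constants in this proof may depend on $p$. For $y\in\R^d$, let $\xi(y)$ be a vector with $|\xi(y)|_F=1$ at distance $1$ from $\R y$. It exists because $d\ge2$. Fix any $\lambda\ge0$, and put $j=\fl\lambda+1$ and $z_1=\lambda z/j$.

The $R$-neighborhoods of the segments $[x,x+z_1]+3iR\xi(z_1)$, $0\le i<J$, are disjoint. So with probability at least $1-(1-p)^J$, some bridge with excess at most $\lambda q/j+R$ $3JR$-follows $[x,x+z_1]$. Put
\[
R_1=6JR,\qquad z_2=z_1+6R_1\bar v,\qquad\xi=\tfrac12R_1\xi(z_2).
\]
Apply Lemma~\ref{pin} with radius $R_1$. For every $x$ and either sign, with probability at least $(1-(1-p)^J)(1-e^{-6J})^2$, there is a bridge from $\fl x$ to $\fl{x+z_2\pm\xi}$ that has excess at most $\lambda q/j+13R_1$ and stays within $30R_1$ of $[x,x+z_2]$.

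Place the site $(i,m)$ at $x+mz_2+i\xi$, and declare a bond open if the corresponding bridge exists. We have $|z_2|_F\ge6R_1$, and $\xi$ has length $R_1/2$ and is at distance $R_1/2$ from $\R z_2$. The range of dependence is therefore bounded by an absolute constant. Fix $J=J(p)$ so that Theorem~\ref{op} applies, and follow an open path for $j$ steps. For $k\ge1$ we obtain, with probability at least $1-Ce^{-ck}$, a bridge with excess at most $\lambda q+13jR_1$ that $C_2(k+\lambda)R$-follows $[x,x+\lambda z]$.

Now apply Lemma~\ref{pin} with radius $C_2(k+\lambda)R$. For all $x$, $\lambda\ge0$ and $k\ge1$, with probability at least $1-Ce^{-ck}$, there is a bridge from $\fl x$ to $\fl{x+\lambda z+C_3(k+\lambda)R\bar v}$ such that
\begin{equation}\label{long}
h\le\lambda q+C_4(k+\lambda)R,\quad\text{and all vertices are within }C_4(k+\lambda)R\text{ of }[x,x+\lambda z].
\end{equation}
Fix a large $k$ and let $\lambda\to\infty$. Since $\ell\le g$, Theorem~\ref{shape} gives $q+C_4R\ge0$. Put $z'=z+C_3R\bar v$ and $q'=q+3C_4R\ge2C_4R$, and define the gauge
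\[
F'(y)=\min\{F(y-\lambda z')+\lambda q':\ 0\le\lambda\le\ell(y)/\ell(z')\}.
\]
Then $F'\le F$ and $N'(z)\le F'(z')\le q'$. A vertex $x'$ of the bridge in \eqref{long} satisfies
\[
N'(x'-x)+N'(x+\lambda z-x')\le\lambda q'+2C_4(k+\lambda)R\le2(\lambda q'+C_4kR).
\]
Consequently
\begin{equation}\label{newmove}
\P\bigl(A_{F'}(x,\,x+\lambda z'+C_3kR\bar v;\,\lambda q'+C_4kR)\bigr)\ge1-Ce^{-ck}.
\end{equation}

We now check \eqref{attain} for $F'$. Given $y$ and $t\ge C_pR$, put
\[
k=\frac{t}{(C_3+C_4+2)R},\qquad y_1=y+t\bar v'-(C_3+1)kR\bar v.
\]
Since $\delta'\le\delta$, we have $y_1=y+t'\bar v'$ with $0\le t'\le t$, so $F'(y_1)\le F'(y)+t$. Write $y_1=y_2+\lambda z'$ with $F'(y_1)=F(y_2)+\lambda q'$. Use \eqref{attain} for $F$, with $y_2$ and $kR$ in place of $y$ and $t$, and follow it by \eqref{newmove}. The total displacement is $y+t\bar v'$, and the total allowance in \eqref{concat} is
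\[
F'(y_1)+(C_4+2)kR\le F'(y)+2t.
\]
The probability of failure is at most $e^{-k}+Ce^{-ck}$, which is at most $e^{-t/(C_pR)}$ if $C_p$ is large.

Finally, write $v=y+\lambda z'$ with $\delta'=F(y)+\lambda q'$. Then $N(-y)=\lambda N(z')$, so \eqref{time} gives
\[
\delta=\delta\ell(y)+\lambda\delta\ell(z')\le F(y)+2\lambda|z'|_F\le(1+2|z'|_F/q')\,\delta'.\qedhere
\]
\end{proof}

The input for Lemma~\ref{update} will come from a long geodesic. Take $c_0$ from Theorem~\ref{kesten}, and fix a constant $\theta\in(0,1]$ such that $\theta\|x\|\le c_0|x|$ for all gauges. Put
\[
r=10s\log M,\qquad a=100r,\qquad R=14da/\theta,\qquad\Omega=\{x:\|x\|\le R,\ \delta|\ell(x)|\le MR\}.
\]

\begin{lem}\label{alt}
There is $p_0=p_0(d)>0$ such that, under the hypotheses of Proposition~\ref{step}, one of the following holds.
\begin{enumerate}
\item[(a)] With probability at least $p_0$, the set $3\Omega$ contains a bridge $\gamma$ with $h(\gamma)\le N(\Delta\gamma)-a$.
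\item[(b)] There is $t_1$ such that, with probability at least $p_0$, the set $3\Omega$ contains a self-avoiding path from $\{\delta\ell\le t_1\}$ to $\{\delta\ell\ge t_1+MR/2\}$ all of whose subpaths have excess at most $5R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi_0$ be the centroid of $\cP$. The centroid of a $(d-1)$-dimensional convex body lies at least a fraction $1/d$ of the width away from each supporting hyperplane. Thus $N-\phi_0\ge\|\cdot\|/d$. Also $|\phi_0|\le\|\cdot\|$. Put $\hat h(\gamma)=h(\gamma)-\theta\phi_0(\Delta\gamma)$.

Take a self-avoiding geodesic from $0$ to $\fl{nv}$. Since $\phi_0(v)=0$ and $g(v)=\ell(v)$, it has $\hat h=o(n)$ almost surely. Cut it into consecutive pieces, ending a piece $\sigma$ as soon as
\begin{equation}\label{stop}
\|\Delta\sigma\|\ge R,\qquad\text{or}\qquad\hat h(\sigma)\le-4a,\qquad\text{or}\qquad\delta|\ell(\Delta\sigma)|\ge MR.
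\end{equation}
One edge lowers $\hat h$ by at most $C\le a$. So every piece, including a final incomplete one, has $\hat h\ge-5a$. A piece that starts at $x$ stays in $x+2\Omega$, so the number of pieces grows linearly in $n$. It follows that, for large $n$, at least half of the complete pieces have $\hat h\le10a$.

Call a self-avoiding path from $x$ a \emph{witness} if it stays in $x+2\Omega$, satisfies \eqref{stop}, and has $\hat h\le10a$. For a given path this is an upper bound on its passage time. Let $p$ be the probability that some witness starts in $\Omega$. Choose a maximal subset of $\Z^d$ no two points of which differ by an element of $\Omega$. Assign to each piece a point $y$ of this set such that the piece starts in $y+\Omega$. Consecutive points differ by an element of $4\Omega$, so by volume comparison there are at most $9^{dk}$ assignments for $k$ pieces. The pieces are edge-disjoint. By Theorem~\ref{bk}, the probability that some self-avoiding path from $0$ has $k$ pieces, at least half of them witnesses, is at most $(2\cdot9^d\sqrt p)^k$. The Borel--Cantelli lemma and the previous paragraph now force $p\ge(4\cdot9^d)^{-2}=:7p_0$.

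Call a self-avoiding path $\sigma$ \emph{fast} if $\tau(\sigma)<c_0|\Delta\sigma|-a$. From $g-\ell\le F$ and \eqref{time}, a minimizer $y$ for $N(x)$ has $g(y)\le(1+1/\delta)\|x\|$. Hence $|x|\le C|x|_F/\delta$, and $3\Omega$ has at most $(CMa/\eps)^d$ lattice points. By Theorem~\ref{kesten}, it contains a fast path with probability at most $C(Ma/\eps)^de^{-ca}$. Since $a\ge\log^2\eps$, this is less than $p_0$ for small $\eps$.

Suppose that (a) fails. Then with probability at least $5p_0$ a witness starts in $\Omega$, while $3\Omega$ contains neither a fast path nor a bridge as in (a). We work on this event. Let $\sigma=(x_0,\ldots,x_m)$ be a subpath of the witness, and choose $i\le j$ maximizing $\ell(x_j)-\ell(x_i)$. This splits $\sigma$ as $\sigma_1\gamma\sigma_2$, where $\gamma$ is a bridge and $\ell(\Delta\sigma_1),\ell(\Delta\sigma_2)\le0$. For $k=1,2$ we have $h(\sigma_k)\ge\tau(\sigma_k)\ge\theta N(\Delta\sigma_k)-a$. Also $h(\gamma)\ge\theta N(\Delta\gamma)-a$. Adding these gives
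\begin{equation}\label{lower}
\hat h(\sigma)\ge\theta(N-\phi_0)(\Delta\sigma)-3a\ge\frac\theta d\|\Delta\sigma\|-3a.
\end{equation}

Applied to the whole witness, \eqref{lower} excludes the first two possibilities in \eqref{stop}. Applied to initial and final segments, it shows that every subpath has $\hat h\le16a$, and hence $h\le16a+4R\le5R$. The witness cannot have $\delta\ell(\Delta\sigma)\le-MR$, since its excess would then be at least $MR/\delta>5R$. So $\delta\ell$ starts in $[-MR,MR]$ and increases by at least $MR$. The witness therefore crosses one of the five intervals $[jMR/2,(j+1)MR/2]$, $|j|\le2$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Suppose first that (b) holds. Put $z=\frac12MR\bar v$, and for $\lambda\in[0,1]$ put $t_2=t_1+\lambda MR/2$. Stop the path in (b) at its first vertex with $\delta\ell\ge t_2$, and discard what precedes the last remaining vertex with $\delta\ell\le t_1$. What is left is a bridge with excess at most $5R$ that $3R$-follows $[t_1\bar v,t_2\bar v]$. By invariance under lattice translations, Lemma~\ref{update} applies with $q=0$, $p=p_0$ and radius $5R$. The resulting gauge is attained at scale $CR\le s\log^2M$, and it satisfies $c\delta/M\le\delta'\le C\delta/M$. This is (ii).

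Now suppose that (a) holds. Since $R/r$ is a constant, $3\Omega$ is covered by $CM$ balls of radius $r$ centered in it. So there are centers $x_*,y_*$ such that, with probability at least $cM^{-2}$, a bridge in $3\Omega$ leads from the first ball to the second with excess at most $N(y_*-x_*)+2r-a$. Put $y=y_*-x_*+12r\bar v$, and note that $\ell(y)\ge0$ and $|y|_F\le7MR$. Translate by a lattice vector and apply Lemma~\ref{pin} with radius $2r$. We find that, for every $x\in\R^d$, the following event $G(x)$ has probability at least $cM^{-2}$: there is a bridge from $\fl x$ to $\fl{x+y}$ with excess at most $N(y)-a/2$ whose vertices $x'$ satisfy $\|x'-x\|\le7R$.

We look for this saving at many places, moving between them in a direction in which $N$ is additive. Choose $\zeta$ with $\ell(\zeta)\ge0$, $F(\zeta)=N(\zeta)$ and $\|\zeta\|=15R$, such that $\pi y$ is a nonnegative multiple of $\pi\zeta$. By \eqref{time}, $|\zeta|_F=15R$. Put $J=M^3$ and $z_0=y+J\zeta+2r\bar v$, so that
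\[
N(z_0)=N(y)+JN(\zeta).
\]
Given $x$, let $x_i=x+i\zeta+r\bar v$ for $1\le i\le J$. The events $G(x_i)$ depend on disjoint sets of edges, so one of them occurs with probability at least $1-e^{-cM}$. By \eqref{attain}, each of the $2J$ events
\[
A_F\bigl(x,x_i;\,iN(\zeta)+2r\bigr),\qquad A_F\bigl(x_i+y,\,x+z_0;\,(J-i)N(\zeta)+2r\bigr)
\]
fails with probability at most $e^{-r/s}=M^{-10}$. Hence, with probability at least $1-e^{-cM}-2M^{-7}$, there is a bridge from $\fl x$ to $\fl{x+z_0}$ that stays within $R_0=CM^3a$ of $x$ and has excess at most
\[
q_0:=N(z_0)-a/4.
\]
We may assume that $R_0\ge|z_0|_F+|q_0|+s$.

Concatenating $\fl{\lambda M^4}$ such bridges succeeds with probability at least $1/2$, for every $\lambda\in[0,1]$. So Lemma~\ref{update} applies with $z=M^4z_0$, $q=M^4q_0$, $p=1/2$ and radius $R_0$. The resulting gauge is attained at scale $CR_0\le M^4s$ and has $\delta'\ge cM^{-4}\delta$. Moreover
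\[
N'(z_0)\le N(z_0)-a/4+CM^{-4}R_0<N(z_0)-M^{-4}\|z_0\|.
\]
Take $\phi\in\cP$ with $\phi(z_0)=N(z_0)$. Every $\psi$ in the subset $\phi+M^{-4}(\cP-\phi)$ of $\cP$ satisfies $\psi(z_0)\ge N(z_0)-M^{-4}\|z_0\|$, and so lies outside $\cP'$. This subset has volume $M^{-4(d-1)}\vol\cP$, which proves (i).
\end{proof}

\section{Proof of Proposition~\ref{tube}}\label{sectube}

Let $e$ be one of the vectors $\pm e_i$. We show that the target can be moved by $e$ at a mean cost of little more than $\kappa$. To do so we cut the path in the middle, translate the second half, and insert a light edge. The use of a translation is suggested by the proof in \cite{Du} that the edge speed of oriented percolation is strictly monotone. The covariance estimate is in the spirit of Newman and Piza \cite{NP}.

For $0\le j\le w^2$, let $T_j$ be the set of vertices within Euclidean distance $w+j$ of $[0,nv]$. Let $y_j=\fl{nv}+je$, and let $X_j$ be the passage time from $0$ to $y_j$ inside $T_j$. Note that $T_j\cup(T_j+e)\subseteq T_{j+1}$. Any $x,x'\in T_j$ are joined inside $T_j$ by a path of at most $C(|x-x'|+w^2)$ edges, which goes by way of the axis. Write $X_j^f$ for the value of $X_j$ after the weight of the edge $f$ is resampled.

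\begin{lem}\label{influence}
We have $\sum_f\E|X_j-X_j^f|\le Cw^{d+4}\sqrt n$.
\end{lem}

\begin{proof}
Translation by a suitable lattice vector of length at most $Cw^2$ makes $T_j$ disjoint from itself, and gives an independent copy $X_j'$ of $X_j$. Since $b\le w$, we have $\tau(0,y_j)\le\min\{X_j,X_j'\}+Cw^3$. Now $\E\tau(0,y_j)\ge\ell(y_j)\ge n-Cw^2$, while $\E X_j\le n+w+bj$ by hypothesis. Therefore
\[
\E|X_j-\E X_j|\le\E|X_j-X_j'|=2\E X_j-2\E\min\{X_j,X_j'\}\le Cw^3.
\]

Write each $\tau_f$ as a nondecreasing function of an independent uniform variable $U_f$ on $[0,1]$. By monotonicity, $\E|X_j-X_j^f|=2\E[X_j(2U_f-1)]$. So the sum in the lemma equals $2\E[(X_j-\E X_j)Z]$, where $Z=\sum_f(2U_f-1)$ runs over the $m\le Cnw^{2d}$ edges of $T_j$. Hoeffding's inequality gives $\P(|Z|>w\sqrt m)\le2e^{-w^2/2}$. Hence the sum is at most $Cw^4\sqrt m+4bm^2e^{-w^2/2}$. The second term is negligible because $n\le e^w$.
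\end{proof}

\begin{lem}\label{insert}
For $0\le j<w^2$ we have $\E X_{j+1}\le\E X_j+\kappa+Cw^{-3}$.
\end{lem}

\begin{proof}
The \emph{window} at $t$ is the set of edges with an endpoint in $\{|\ell-t|\le w^4\}$. There are $cn/w^4$ disjoint windows with $t\in[n/4,3n/4]$. Choose one on which the sum of $\E|X_{j+1}-X_{j+1}^f|$ is smallest. Let $\mathcal L$ and $\mathcal R'$ be generated by the weights inside $\{\ell<t-w^4\}$ and $\{\ell>t+w^4\}$ respectively, and let $\mathcal G=\mathcal L\vee\mathcal R'$. Resampling the window one edge at a time and using Lemma~\ref{influence}, we get
\begin{equation}\label{quiet}
\E\bigl|X_{j+1}-\E[X_{j+1}\mid\mathcal G]\bigr|\le Cw^{d+8}/\sqrt n\le Cw^{-8d-15}.
\end{equation}

Let $S=\{x\in T_j:t\le\ell(x)\le t+|\ell|\}$. It has diameter at most $Cw^2$ and at most $Cw^{2d}$ points. For $x\in S$ define three passage times:
\begin{itemize}
\item $L_x$, from $0$ to $x$ inside $T_j\cap\{\ell\le t+w^4/2\}$;
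\item $R_x$, from $x$ to $y_j$ inside $T_j\cap\{\ell\ge t-w^4/2\}$;
\item $R_x'$, from $x+e$ to $y_{j+1}$ inside the translate of the latter set by $e$.
\end{itemize}
Let $\mathcal R$ be generated by the weights inside $\{\ell>t+w^4\}-e$. Put $q=w^{-4d-6}$, and let
\[
\hat L_x=\inf\{z:\P(L_x\le z\mid\mathcal L)\ge q\}.
\]
Define $\hat R_x$ and $\hat R'_x$ in the same way, conditioning on $\mathcal R$ and $\mathcal R'$ respectively. The families $(\hat R_x)$ and $(\hat R'_x)$ have the same law, and each is independent of $(\hat L_x)$. Hence
\[
Y=\min_{x\in S}(\hat L_x+\hat R_x)\qquad\text{and}\qquad Y'=\min_{x\in S}(\hat L_x+\hat R'_x)
\]
have the same law.

We first compare $Y$ with $X_j$. Let $x\in S$ be the first vertex with $\ell\ge t$ on a self-avoiding path that realizes $X_j$. Then $X_j=L_x+R_x$ unless the path later enters $\{\ell<t-w^4/2\}$. In that case it must return to $S$. By optimality, it then contains a path starting in $S$ with at least $cw^4$ edges and passage time at most $Cbw^2\le Cw^3$. By Theorem~\ref{kesten} this has probability at most $Ce^{-cw^4}$. In any case $Y\le Cbn$.

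Given $\mathcal L$, the variable $L_x$ depends on at most $Cw^{2d+2}$ further weights, so $|\hat L_x-L_x|\le Cw^{2d+3}$. Also $\P(L_x<\hat L_x)\le q$. The same holds for $R_x$. Thus
\begin{equation}\label{YX}
\E Y-\E X_j\le\sum_{x\in S}\E\bigl[(\hat L_x-L_x)_++(\hat R_x-R_x)_+\bigr]+Cbne^{-cw^4}\le Cqw^{4d+3}=Cw^{-3}.
\end{equation}

Next we compare $X_{j+1}$ with $Y'$. Condition on $\mathcal G$, and let $x$ attain the minimum defining $Y'$. The three events
\[
\{L_x\le\hat L_x\},\qquad\{\tau_{\{x,x+e\}}\le\kappa\},\qquad\{R'_x\le\hat R'_x\}
\]
are decreasing in the weights of the window. Their conditional probabilities are at least $q$, $\mu([0,\kappa])$ and $q$. Here we use that $L_x$ does not depend on the weights that generate $\mathcal R'$, nor $R'_x$ on those that generate $\mathcal L$. By Harris' inequality, $\P(X_{j+1}\le Y'+\kappa\mid\mathcal G)\ge cq^2$. It follows that
\[
cq^2\bigl(\E[X_{j+1}\mid\mathcal G]-Y'-\kappa\bigr)\le\E\bigl[\,|X_{j+1}-\E[X_{j+1}\mid\mathcal G]|\bigm|\mathcal G\bigr].
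\]
Taking expectations and using \eqref{quiet} gives $\E X_{j+1}\le\E Y'+\kappa+Cw^{-3}$. Since $\E Y'=\E Y$, the lemma follows from \eqref{YX}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tube}]
Put $\kappa'=\kappa+2/w$ and $\vartheta_0=w^2/n$. Summing Lemma~\ref{insert} over $j$ gives $g(nv+w^2e)\le\E X_{w^2}+C\le n+\kappa'w^2$. That is,
\begin{equation}\label{cheap}
g(v+\vartheta_0e)\le1+\kappa'\vartheta_0\qquad\text{for all }e\in\{\pm e_1,\ldots,\pm e_d\}.
\end{equation}
Since $\ell\le g$, this implies $|\ell(e_i)|\le\kappa'$ for all $i$. Let $e^i=\pm e_i$ have the sign of $v_i$. By Lemma~\ref{kappa}, $\kappa\|v\|_1\le g(v)=1$, so
\[
\sum_i|v_i|\bigl(\kappa'-\ell(e^i)\bigr)=\kappa'\|v\|_1-1\le2\|v\|_1/w.
\]
All the terms are nonnegative. Taking $e=e^i$ with $|v_i|$ largest, we get $\kappa'\le\ell(e)+2d/w$.

Now divide \eqref{cheap} by $1+\vartheta_0\ell(e)\in[\frac12,2]$. With $\vartheta_1=\vartheta_0/(1+\vartheta_0\ell(e))$, we obtain
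\[
g(v+\vartheta_1\pi e)\le1+2d\vartheta_1/w.
\]
By Lemma~\ref{kappa} again, $g(\pi e)\ge g(e)-\kappa'\ge c$. Take $u=\pi e/|\pi e|$ and $\vartheta=\vartheta_1|\pi e|$.
\end{proof}

\section{Proof of Theorem~\ref{geometry}}

From here on the weights are no longer truncated. For $x\in B_\mu$ and $0<r<1$, consider the convex set of functionals
\[
S(x,r)=\{\ell:|\ell|\le1,\ \max\nolimits_{B_\mu}\ell\le\ell(x)+r\}.
\]
If its volume is $V>0$, then it contains a ball of radius $cV$, centered at $\ell$ say. Let $y\in B_\mu$ satisfy $\ell(y)\ge\max_{B_\mu}\ell-r$. For $|\psi|\le cV$ we have $(\ell+\psi)(y)\le(\ell+\psi)(x)+r$, and hence $\psi(y-x)\le2r$. So $|y-x|\le Cr/V$. These points $y$ include a cap of depth $cr$, and Theorem~\ref{main} gives
\begin{equation}\label{frost}
\vol S(x,r)\le Cr^\alpha.
\end{equation}

The outer normals at $x$ of length at most one lie in $S(x,r)$ for every $r$, which proves (1). Almost every functional attains its maximum over $B_\mu$ at a single point, and that point is extreme. Push Lebesgue measure on $\{|\ell|\le1\}$ forward by this map. By \eqref{frost}, the resulting measure on $\ext(B_\mu)$ gives mass at most $Cr^\alpha$ to sets of diameter $r$. The mass distribution principle proves (2).

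For (3), let $d=2$. Take $x,x'\in\partial B_\mu$ with $|x-x'|\le r$, where $r>0$ is small. Let $\ell,\ell'\le g$ satisfy $\ell(x)=\ell'(x')=1$, and suppose that $\sigma=|\ell-\ell'|>0$. Since $\ell(x-x')\ge0$, we have $\ell'(x)\ge1-\sigma r$. So the maximum of $(\ell+\ell')/2$ over $B_\mu$ lies in $[1-\sigma r,1]$. The cap of depth $\sigma r$ in the direction of this functional is therefore contained in the parallelogram
\[
\{y:1-4\sigma r\le\ell(y)\le1,\ 1-4\sigma r\le\ell'(y)\le1\}.
\]
The angle between $\ell$ and $\ell'$ is at least $c\sigma$, since both have dual norm one. It is bounded away from $\pi$, since both are at least $1/2$ at $x$. So the parallelogram has diameter at most $Cr$. Theorem~\ref{main} gives $(\sigma r)^{1-\alpha}\le Cr$, and hence $\sigma\le Cr^\alpha$. Taking $x=x'$ and $r\to0$ shows that the supporting functional at each boundary point is unique. Taking $r=|x-x'|$ shows that it is $\alpha$-H\"older continuous. \qed

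\section{Proof of Theorem~\ref{coex}}

We follow Hoffman's strategy \cite{Ho}, extended to infinitely many species as in \cite{DH}. To work in any dimension we use the averaged Busemann functions of Damron and Hanson \cite{DHa}.

Let $\ell$ be an extreme point of the dual ball $B^*=\{\ell:\ell\le g\}$. Put $S_t=\{y\in\Z^d:\ell(y)\ge t\}$ and
\[
\Phi_t(x)=\tau(0,S_t)-\tau(x,S_t).
\]
Choose $t$ uniformly in $[0,n]$, independently of the weights. Since $|\Phi_t(x)|\le\tau(0,x)$, the field $\Phi_t$ converges in law to a field $\Phi$ along a subsequence of values of $n$.

\begin{lem}\label{buse}
For every $x\in\Z^d$, $\Phi(kx)/k\to\ell(x)$ in $L^1$ as $k\to\infty$.
\end{lem}

\begin{proof}
A lattice translation only shifts $t$ by a constant, so $\Phi$ has stationary increments. Put $m(t)=\E\tau(0,S_t)$. Then $\E\Phi_t(x)=m(t)-m(t-\ell(x))$ for fixed $t$, and $m(t)/t\to1$ by Theorem~\ref{shape}. Averaging over $t$ and using uniform integrability gives $\E\Phi(x)=\ell(x)$.

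By the ergodic theorem, $\Phi(kx)/k$ converges in $L^1$ to some $\rho(x)$ with mean $\ell(x)$. Translating the increments by $z$ changes $\Phi(kx)$ by at most $2\E\tau(0,z)$ in $L^1$, so $\rho(x)$ is translation invariant. It follows that $(\Phi(kx+ky)-\Phi(kx))/k\to\rho(y)$ in $L^1$, and therefore $\rho$ is additive. Also $\rho\le g$, because $\Phi(kx)$ is stochastically dominated by $\tau(0,kx)$. Thus $\rho$ is a random element of $B^*$ whose mean is the extreme point $\ell$. Hence $\rho=\ell$ almost surely.
\end{proof}

By Theorem~\ref{geometry}, $B^*$ has infinitely many extreme points, and no two of them lie on the same ray. So we can choose extreme points $\ell_1,\ell_2,\ldots$ and signed coordinate vectors $e,e'$ such that $\ell_i(e)>0$ and the ratios $\ell_i(e')/\ell_i(e)$ are strictly increasing. Then there are integer combinations $u_i$ of $e$ and $e'$ with
\[
\ell_i(u_i)>0>\ell_j(u_i)\qquad\text{for all }j<i.
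\]
Let $\Phi^i$ be the field associated with $\ell_i$. Choose $x_i=k_iu_i$ inductively, with $k_i$ large. By Lemma~\ref{buse} we can arrange that
\[
\P\bigl(\Phi^i(x_i)\le\Phi^i(x_j)\bigr)\le\eta4^{-\max\{i,j\}}\qquad\text{for all }i\ne j.
\]
Let $\eta_i$ be the sum of the right side over $j\ne i$, so that $\sum_i\eta_i\le\eta$.

Fix $i\le m$, and let $V_i^m$ be the territory of species $i$ when only the first $m$ species compete. Let $E_t$ be the event that $\Phi^i_t(x_i)>\Phi^i_t(x_j)$ for all $j\le m$ with $j\ne i$. This is an open condition, so the portmanteau theorem gives $\limsup_{t\to\infty}\P(E_t)\ge1-\eta_i$. By Fatou's lemma, with probability at least $1-\eta_i$ the event $E_t$ occurs for arbitrarily large $t$. On $E_t$ the set $V_i^m$ meets $\{\ell_i\ge t\}$. Hence $V_i^m$ is infinite with probability at least $1-\eta_i$.

The sets $V_i^m$ decrease to $V_i$ as $m\to\infty$, so with probability at least $1-\eta_i$ they are all infinite. A geodesic from $x_i$ to a point of $V_i^m$ stays in $V_i^m$. On that event, then, each $V_i^m$ meets each of the finite sets $\{y:\|y-x_i\|_1=k\}$, and so does their intersection $V_i$. A union bound over $i$ completes the proof. \qed

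\end{document}
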